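\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbf P}
\newcommand{\n}{\mathbf n}
\newcommand{\s}{\sigma}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{The equators of the Wulff crystal become circles at criticality for the three-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The surface tension of the Ising model on $\Z^3$ is expected to become isotropic at the critical point. We prove this for all interfaces parallel to a coordinate axis: as $\beta\searrow\beta_c$, their tensions are asymptotically equal. Equivalently, the three equatorial sections of the Wulff crystal converge to Euclidean disks. No scaling limit and no hypothesis on critical exponents is used. We view an interface in a slab as a particle of small mass in a planar reflection positive model, and we show with random currents that the slab can be chosen thick enough to see the true surface tension.
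\end{abstract}

\section{Introduction}

\paragraph{Definition of the model}
Let $\Lambda\subset\Z^3$ be finite, $\beta>0$ and $h\ge0$. The Ising measure $\mu^\xi_{\Lambda,\beta,h}$ gives to a configuration $\s\in\{\pm1\}^{\Z^3}$, equal to $\xi$ outside $\Lambda$, the weight
$$\exp\Big(\beta\sum_{xy}\s_x\s_y+h\sum_{x\in\Lambda}\s_x\Big),$$
where the first sum runs over the edges meeting $\Lambda$. We write $Z^\xi_\Lambda$ for the partition function, $\av{\cdot}^\xi_\Lambda$ for the expectation and $\av{\cdot\,;\cdot}^\xi_\Lambda$ for the covariance. The field $h$ is zero unless it is mentioned.

\paragraph{The different phases}
The spontaneous magnetization $m=\av{\s_0}^+_{\Z^3,\beta}$ is positive exactly when $\beta>\beta_c$. It tends to $0$ as $\beta\searrow\beta_c$ \cite{ADS}, and $m\ge c\sqrt{\beta-\beta_c}$ near $\beta_c$ \cite{ABF}. At fixed $\beta>\beta_c$, the model is well understood: it orders in thick slabs \cite{Bod05} and its truncated correlations decay exponentially \cite{DGR,GPPS}. Much less is known in the near-critical regime, where the existence of the critical exponents and of the scaling limit is open.

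\paragraph{Main statement}
For a unit vector $u$, let $Z^u_\Lambda$ be the partition function with boundary condition $+$ on $\{x\cdot u\ge0\}$ and $-$ elsewhere. With $\Lambda_n=\{-n,\dots,n\}^3$, the \emph{surface tension} is
$$\tau_\beta(u)=\lim_{n\to\infty}\frac{-\log(Z^u_{\Lambda_n}/Z^+_{\Lambda_n})}{\mathrm{Area}(u^\perp\cap[-n,n]^3)}.$$
For $\beta>\beta_c$, its homogeneous extension is a norm on $\R^3$ \cite{LP,MMR}.

\begin{theorem}\label{thm}
For the Ising model on $\Z^3$, $\tau_\beta(u)/\tau_\beta(e_1)\to1$ as $\beta\searrow\beta_c$, uniformly over the unit vectors $u$ lying in a coordinate plane.
\end{theorem}

The surface tension is the rate of a large deviation of surface order, and the volume tends to infinity before $\beta$ tends to $\beta_c$. A proof must therefore find a source of rotational symmetry, and also control finite-size effects uniformly in $\beta$.

We work in a periodic slab of thickness $L$. Seen from above, an interface crossing the slab is a line. We show that reflection positivity in the axes and in the diagonals forces the tension of this line to be almost isotropic when it is small, that is, when $L\tau_\beta\ll1$. We also show that this tension is close to $L\tau_\beta$ once $L$ is somewhat larger than $m^{-2}$. The classical bound $\tau_\beta(e_1)\le2\beta m^2$ of \cite{BLP} just fails to make the two requirements compatible. The third ingredient improves it by a power of $m$.

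\paragraph{Wulff crystal}
A large droplet of one phase inside the other takes the shape of the \emph{Wulff crystal}
$$W_\beta=\{x\in\R^3: x\cdot u\le\tau_\beta(u)\text{ for every unit vector }u\};$$
see \cite{Bod99,CP,Bod05}. By convexity and symmetry, the section of $W_\beta$ by a coordinate plane equals its projection on that plane, whose support function is the restriction of $\tau_\beta$. Theorem~\ref{thm} thus has the following consequence.

\begin{corollary}
As $\beta\searrow\beta_c$, the section of $W_\beta/\tau_\beta(e_1)$ by each coordinate plane, and its projection on that plane, tend to the unit disk. In particular, the diameter of its faces orthogonal to the axes tends to $0$.
\end{corollary}

\paragraph{Other models}
Our starting point is the theorem of Duminil-Copin \cite{Dum}, who deduced from the near-critical scaling limit that the Wulff crystal of site percolation on the triangular lattice becomes a disk. For the planar Ising model, this follows from the exact solution; see \cite{CM}. Manolescu and Mohanarangan \cite{MM} treated self-dual FK percolation as $q\searrow4$, and Liu and Slade \cite{LS} treated the correlation length of high-dimensional models. Away from criticality, exact isotropy is exceptional \cite{DG}. These results concern a two-point function, or a planar interface dual to one. We know of no earlier result on the isotropy of the Ising surface tension in three dimensions.

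\paragraph{An open question}
One expects $W_\beta/\tau_\beta(e_1)$ to tend to the unit ball, and we do not prove this. Our method needs the interface to contain the axis along which the slab is periodic. For the other directions, Theorem~\ref{thm} only says that every limit shape lies between the convex hull of the three disks and the intersection of the three cylinders built on them.

\paragraph{Notation}
From now on $\beta>\beta_c$ is close to $\beta_c$, we write $\tau=\tau_\beta$, and $\alpha=10^{-4}$. Constants $c,C>0$ do not depend on $\beta$. A quantity is \emph{negligible in $n$} if it is $O(n^{-K})$ for every $K$, uniformly in $\beta$. The Euclidean norm is $|\cdot|$. Distances and diameters refer to the supremum norm unless stated otherwise, and $\Lambda_n(x)=x+\Lambda_n$. We set $\Z_L=\Z/L\Z$ and $\mathbb S_L=\Z^2\times\Z_L$, and we call the first two directions horizontal. For $x\in\R^2$, $\tau(x)$ means $\tau(x,0)$.

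\subsection{Four inputs}
We use freely the Griffiths, FKG and GHS inequalities, the random-cluster representation, and the uniqueness of the Gibbs measure for $h>0$. We also need the following results.

\medskip\noindent\emph{Lebowitz's inequalities} \cite{Leb74,Leb77}. Let $\av\cdot$ and $\av\cdot'$ have the same ferromagnetic couplings, and fields (boundary fields included) satisfying $|h'_x|\le h_x$. Then
\begin{align}
\av{\s_x\s_y\s_z\s_t}&\le\av{\s_x\s_y}\av{\s_z\s_t}+\av{\s_x\s_z}\av{\s_y\s_t}+\av{\s_x\s_t}\av{\s_y\s_z},\label{L1}\\
\av{\s_x;\s_y}&\le\av{\s_x;\s_y}',\label{L2}\\
\av{\s_y\s_z}-\av{\s_y\s_z}'&\ge\big|\av{\s_x\s_y}\av{\s_x\s_z}'-\av{\s_x\s_y}'\av{\s_x\s_z}\big|.\label{L3}
\end{align}

\noindent\emph{Gaussian domination} \cite{FSS}. Consider a torus with even sides, in a constant field $h\ge0$. If $f$ is the divergence of a flow of energy $\mathcal E$ (the sum of its squares over the edges), then
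\begin{equation}\label{GD}
\av{e^{f\cdot\s}}\le e^{\mathcal E/2\beta},\qquad\text{hence}\qquad\mu[f\cdot\s\ge a]\le e^{-\beta a^2/2\mathcal E}\quad(a\ge0).
\end{equation}
For $h>0$ and finitely supported flows, this passes to $\Z^3$ and to $\mathbb S_L$ with $L$ even.

\medskip\noindent\emph{The sub-critical phase.} For $\beta'\in[\beta_c/2,\beta_c]$, set $S(k)=\av{\s_0\s_{ke_1}}_{\beta'}$, $\chi=\sum_x\av{\s_0\s_x}_{\beta'}$ and $B=\sum_x\av{\s_0\s_x}^2_{\beta'}$. By \cite{FSS,MMS},
\begin{equation}\label{IR}
S(\|x\|_1)\le\av{\s_0\s_x}_{\beta'}\le S(\|x\|_\infty),\qquad S(k)\le C\min\{1/k,\chi/k^3\}.
\end{equation}
For $\beta'<\beta_c$, the inequality of Aizenman and Graham \cite{AG} gives
\begin{equation}\label{AG}
(1+CB)\,\frac{d\chi}{d\beta'}\ge c\chi^2-CB\chi .
\end{equation}
Let $\mathcal L(\beta')$ be the smallest $k\ge1$ such that some set $V\ni0$ of diameter at most $2k$ satisfies $\beta'\sum_{x\in V,\,y\notin V,\,y\sim x}\av{\s_0\s_x}^{\rm free}_{V}<1/2$. The modified Simon inequality \cite{DT} yields $\av{\s_0}^+_{\Lambda_r,\beta'}\le Ce^{-cr/\mathcal L(\beta')}$. Duminil-Copin and Panis \cite[Theorem 1.3]{DP} proved that
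\begin{equation}\label{DP}
S(k)\ge\frac{c}{\chi+k\sum_{i\le4k}(i+2)S(i)}\qquad\text{for }C\le k\le\mathcal L(\beta').
\end{equation}

\noindent\emph{The cross theorem} of Bernstein and Siciak \cite[Chapter 5]{JP}. Let $\mathcal R=\{|\re w|<a,\ |\im w|<b\}$ and $I=\mathcal R\cap\R$. Let $\omega(w)$ be the probability that Brownian motion from $w$ leaves $\mathcal R$ before hitting $I$. A bounded function on $(I\times\mathcal R)\cup(\mathcal R\times I)$ which is holomorphic in each variable when the other one is in $I$ extends holomorphically, with the same bound, to $\{\omega(w_1)+\omega(w_2)<1\}$.

\section{Proof of Theorem~\ref{thm}}

We compare $\tau$ with the rate of decay of a disorder correlation in the sense of \cite{KC}. Identify the dual lattice of $\Z^2$ with $\Z^2$, and choose a dual path from $0$ to $x$. The \emph{cut} is the set of horizontal edges of $\mathbb S_L$ whose projection crosses this path. If $\Omega\subset\Z^2$ is finite and every edge of the cut meets $\Omega\times\Z_L$, set
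$$D_{L,\Omega}(x)=\Big\langle\prod_{uv\in\rm cut}e^{-2\beta\s_u\s_v}\Big\rangle^+_{\Omega\times\Z_L}.$$
This is the factor by which the partition function changes when the couplings of the cut are reversed. It is also the probability, for the wired random-cluster measure, of the decreasing event that no open cycle uses the cut an odd number of times. Hence it increases with $\Omega$ to a limit $D(x)\in(0,1]$. The limit does not depend on the path, has the symmetries of $\Z^2$, and satisfies $D(x+y)\ge D(x)D(y)$ by FKG. The \emph{line tension} $t(x)=-\lim_k\frac1k\log D(kx)$ therefore extends to a symmetric seminorm on $\R^2$, and
\begin{equation}\label{decay}
D(x)\le e^{-t(x)}\le e^{-t(e_1)|x|/2}.
\end{equation}

The plus state of $\mathbb S_L$ is reflection positive in the vertical planes over the axes and diagonals of the dual lattice. Let $\vartheta$ be the reflection in one of these four lines through $0$. Letting the cut from $\vartheta x$ to $y$ pass through $0$, we obtain
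\begin{equation}\label{RP}
\sum_{x,y}\overline{f(x)}f(y)D(y-\vartheta x)\ge0
\end{equation}
for every $f$ with finite support in one of the two closed half-planes.

The theorem follows from the next two propositions.

\begin{proposition}\label{conditions}
There exist integers $\ell=\ell(\beta)$ and $L=L(\beta)$, with $\ell/L\to0$ and $1/L\le L\tau(e_1)\to0$ as $\beta\searrow\beta_c$, such that the following hold for $n=L^{500}$:
\begin{enumerate}
\item[\rm P1] $t(x)\le L\tau(x)$ for every $x$;
\item[\rm P2] $D(x)\le4e^{-(L-\ell)\tau(x)}$ for $|x|\le n^2$;
\item[\rm P3] $D(ne_1)\ge e^{-(t(e_1)+L^{-2})n}$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{round}
Consider a sequence of triples $(D,\kappa,j)$ with $\kappa\to0^+$ and $j\ge1/\kappa$ even. Assume that $D:\Z^2\to(0,1]$ has the lattice symmetries, satisfies \eqref{RP}, and is bounded by $e^{-\kappa|x|}$. Define the norm
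$$N(v)=\kappa\Big(\frac1{j!}\sum_xD(x)(x\cdot v)^j\Big)^{1/j}.$$
If $\liminf N(e_1)>0$, then $N(v)/N(e_1)\to1$ uniformly in $|v|=1$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm}]
Put $t_1=t(e_1)$ and $\kappa=t_1/2$. Properties P1--P3 give $t_1=(1+o(1))L\tau(e_1)$, so that $\kappa\to0^+$. Denote by $t^*$ and $\tau^*$ the dual norms on $\R^2$. We apply Proposition~\ref{round} twice.

At fixed $\beta$, $N/\kappa\to t^*$ as $j\to\infty$. The upper bound comes from \eqref{decay}, and the lower bound from one term with $t(x)\sim j$ and Stirling's formula. Moreover $t^*(e_1)=1/t_1$. Choosing $j=j(\beta)$ very large, we get $t^*(v)=(1+o(1))|v|/t_1$. By duality and P1,
$$L\tau(u)\ge t(u)=(1+o(1))L\tau(e_1)\qquad\text{for }|u|=1.$$

Now let $j$ be the even integer closest to $t_1n$. The term $x=ne_1$ and P3 give $N(e_1)/\kappa\ge(1-o(1))/t_1$. Let $|v|=1$. Since $|x\cdot v|\le\tau(x)\tau^*(v)$ and $e^{-s}s^j\le j!$, property P2 gives
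$$\frac1{j!}\sum_{|x|\le n^2}D(x)(x\cdot v)^j\le Cn^4\Big(\frac{\tau^*(v)}{L-\ell}\Big)^j.$$
By \eqref{decay}, the other terms contribute at most $1$. As $\log n=o(j)$ and $\tau^*(v)/L\to\infty$, we find $N(v)/\kappa\le(1+o(1))\tau^*(v)/L$. Proposition~\ref{round} then yields $\tau^*(v)\ge(1-o(1))/\tau(e_1)$. By duality, $\tau(u)\le(1+o(1))\tau(e_1)$ for $|u|=1$.
\end{proof}

We first prove Proposition~\ref{round}. The rest of the paper is devoted to Proposition~\ref{conditions}.

\subsection{Proof of Proposition~\ref{round}}

The statement is close in spirit to the theorem of Borchers and Buchholz \cite{BB}, in which locality makes the boundary of an energy-momentum spectrum Lorentz invariant. Set $\Phi(k)=\sum_xD(x)e^{i\kappa k\cdot x}$. We continue $\Phi$ analytically along complex rotations, and then use Liouville's theorem.

\medskip\noindent\emph{One variable.} Let $e$ be a unit vector along an axis or a diagonal, so that $x\cdot e\in a\Z$ with $a=1$ or $a=1/\sqrt2$. For real $q$, put
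$$g_n=\sum_{x\cdot e=an}D(x)e^{i\kappa q\,x\cdot e^\perp}.$$
Applying \eqref{RP} to truncated plane waves shows that $(g_{n+n'})_{n,n'\ge0}$ is positive semidefinite. Hence $g_n=\int\lambda^{|n|}d\nu(\lambda)$ for a positive measure $\nu$ on $\R$. The bound on $D$ shows that $\nu$ has mass at most $C/\kappa$ and is carried by $|\lambda|\le e^{-a\kappa}$. Thus
$$\Phi(ze+qe^\perp)=\int\frac{1-\lambda^2}{(1-\lambda e^{ia\kappa z})(1-\lambda e^{-ia\kappa z})}\,d\nu(\lambda).$$
On any compact subset of $\C\setminus\pm i[1,\infty)$, and for small $\kappa$, the right side is holomorphic in $z$ and is $O(\kappa^{-3})$, uniformly in $q$.

\medskip\noindent\emph{Two variables.} The map $\sinh$ sends the strip $|\im w|<\pi/2$ conformally onto this slit plane. Write $k=(\sinh w_1,\sinh w_2)$ and apply the cross theorem in rectangles exhausting the strip, for which $\omega(w)\to\frac2\pi|\im w|$. For small $\kappa$, we obtain a holomorphic extension of $\Phi$, of size $O(\kappa^{-3})$, near any given compact subset of
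$$\mathcal O=\{|\im w_1|+|\im w_2|<\pi/2\}.$$
Let $\varepsilon=1/10$, and define the star-shaped open sets
\begin{gather*}
H=\sinh\{|\im w|<\tfrac\pi2-\varepsilon\}=\{x+iy:y^2<\cos^2\varepsilon+x^2\cot^2\varepsilon\},\\
V=\{k\in\C^2:|k_1^2+k_2^2|<1/9\},\qquad U=V\cap(H\times H).
\end{gather*}
We claim that $U\subset\mathcal O$. Otherwise $U$, being connected, contains a point with $|\im w_1|+|\im w_2|=\pi/2$. In the identity
$$1+k_1^2+k_2^2=\cosh(w_1+w_2)\cosh(w_1-w_2),$$
one factor is then purely imaginary, and the other has argument at most $\pi/2-2\varepsilon$ in absolute value. The product is at distance at least $\sin2\varepsilon>1/9$ from $1$, a contradiction.

Using the diagonals, $\Phi$ extends in the same way to the image $U'$ of $U$ under the rotation by $\pi/4$. Moreover $U\cup U'=V$. Indeed, suppose that $k=x+iy$, with $x,y\in\R^2$, lies in $V\setminus(U\cup U')$. Then $|y|\ge\cos\varepsilon$, and $|x\cdot e|\le|y|\tan\varepsilon$ holds for one axis vector $e$ and for one diagonal vector $e$. Hence $|x|\le|y|\tan\varepsilon/\sin\frac\pi8\le|y|/3$. This gives $\re(k_1^2+k_2^2)=|x|^2-|y|^2<-1/2$, which is impossible.

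Any compact subset of $V$ is covered by two star-shaped open sets, relatively compact in $U$ and in $U'$. Their intersection is connected and contains $0$, so the two extensions agree. Thus, for small $\kappa$, $\Phi$ is holomorphic and $O(\kappa^{-3})$ near any given compact subset of $V$.

\medskip\noindent\emph{Conclusion.} For $\theta\in\C$, let $e_\theta=(\cos\theta,\sin\theta)$ and
$$\phi(\theta)=\frac1j\log\Big|\frac{\kappa^j}{j!}\sum_xD(x)(x\cdot e_\theta)^j\Big|.$$
This function is subharmonic, and equals $\log N(e_\theta)$ on $\R$. For every $T$, the set $\{ze_\theta:|z|\le1/4,\ |\im\theta|\le T\}$ is compact in $V$. Cauchy's estimate in $z$ and $j\ge1/\kappa$ give $\phi\le\log4+o(1)$ on $\{|\im\theta|\le T\}$.

Take any subsequence along which the norms $N$ converge, to $N_\infty$ say. By the Brelot--Cartan theorem \cite[Section 3.4]{Ran}, $\limsup\phi$ agrees outside a polar set with a subharmonic function on $\C$ bounded above by $\log4$. Such a function is constant. A polar set contains no interval, so the continuous function $N_\infty$ is constant on the unit circle. The constant is positive by assumption.\qed

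\subsection{Avoiding a path with random currents}

We recall the representation of \cite{Aiz}. Let $G$ be a finite graph with couplings $J_e\ge0$. Nonnegative fields and plus boundary conditions are encoded by a ghost vertex $g$ with $\s_g=1$. A current $\n\in\mathbb N^{E(G)}$ has weight $\prod_eJ_e^{\n_e}/\n_e!$, and its sources are its vertices of odd degree. Under $\bP^{S}$, the currents $\n_1,\n_2$ are independent, $\n_1$ has source set $S$, and $\n_2$ has no source. We write $\bP=\bP^\emptyset$. Connections and clusters refer to $\n_1+\n_2$.

By the switching lemma, $\av{\prod_{x\in A}\s_x}^2$ is, for $|A|$ even, the $\bP$-probability that each cluster contains an even number of vertices of $A$. In the absence of a ghost, giving independent signs to the clusters therefore produces the product of two independent Ising configurations.

Let $\mathcal C$ be the union of the clusters meeting a set $B$. Given $\mathcal C$, the currents outside it have the law $\bP$ of the graph $G\setminus\mathcal C$. With $X=\av{\s_x\s_y}_{G\setminus\mathcal C}$, set to $0$ if $x$ or $y$ is in $\mathcal C$, we have
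\begin{equation}\label{cond}
\mathbf E[X^2]=\bP[x\con y\ncon B],\qquad\mathbf E[X]=\av{\s_x\s_y}\,\bP^{xy}[x\ncon B].
\end{equation}
If $B=\{a\}$, the switching lemma gives $\mathbf E[X]=\av{\s_x\s_y}-\av{\s_x\s_a}\av{\s_a\s_y}$, which is $\av{\s_x;\s_y}$ for $a=g$. Since $\mathbf E[X^2]\ge\mathbf E[X]^2$, it follows that
\begin{equation}\label{three}
\bP[x\con a\con y]\le2\av{\s_x\s_y}\av{\s_x\s_a}\av{\s_y\s_a}.
\end{equation}

Exploring a path in a current removes edges around it, which could make the path harder to reach. The next lemma shows that this costs only a power.

\begin{lemma}\label{path}
Let $x,y,x',y'$ be distinct vertices. With $\gamma$ ranging over paths from $x$ to $y$, and $\gamma'$ over paths from $x'$ to $y'$,
\begin{align}
\bP^{xy}[x\ncon B]&\le\max_\gamma\bP[\gamma\ncon B]^{1/2},\label{pa}\\
\bP[x\con y\ncon B]&\le\av{\s_x\s_y}^2\max_\gamma\bP[\gamma\ncon B]^{1/2},\label{pb}\\
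\bP[x\con y\ncon x'\con y']&\le\max_{\gamma,\gamma'}\bP[\gamma\ncon\gamma']^{1/4}.\label{pc}
\end{align}
In particular, $\av{\s_x;\s_y}\le\max_\gamma\bP[\gamma\ncon g]^{1/2}$.
\end{lemma}

\begin{proof}
Fix disjoint vertex sets $A$ and $B$. Let $Z_E$ be the weight of the sourceless currents vanishing on the edge set $E$. Let $W(E_1,E_2)$ be the weight of the sourceless pairs such that $\n_i$ vanishes on $E_i$ and $A\ncon B$. Put $p(E)=W(E,\emptyset)/(Z_EZ_\emptyset)$.

Let $E,F$ be disjoint edge sets, such that the edges of $E$ meet $A$ and those of $F$ meet $B$. Decompose according to $\mathcal C$. No edge of $E$ lies inside $\mathcal C$, and no edge of $F$ lies inside its complement. Hence
\begin{gather*}
W(E\cup F,\emptyset)=\sum_{\mathcal C} w_{\mathcal C}a_{\mathcal C}b_{\mathcal C},\\
W(E\cup F,E)=\sum_{\mathcal C} w_{\mathcal C}a_{\mathcal C}^2,\qquad W(F,\emptyset)=\sum_{\mathcal C} w_{\mathcal C}b_{\mathcal C}^2.
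\end{gather*}
Here $w_{\mathcal C}\ge0$ is the weight of the pair inside $\mathcal C$, while $a_{\mathcal C}$ and $b_{\mathcal C}$ are the weights of one sourceless current outside $\mathcal C$, with and without the constraint on $E$. We have $W(E\cup F,E)\le Z_{E\cup F}Z_E$, and $Z_EZ_F\le Z_{E\cup F}Z_\emptyset$ by Griffiths' inequality. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{CS}
p(E\cup F)^2\le p(F).
\end{equation}
Taking $F=\emptyset$ gives $p(E)^2\le\bP[A\ncon B]$, and the same holds for $p(F)$ by symmetry.

Under $\bP^{xy}$, explore the backbone of $\n_1$. Starting from $x$, reveal the unexplored edges at the current vertex until an odd one is found, cross it, and stop on reaching another source. Let $A$ be the set of visited vertices and $E$ the set of revealed edges. The rest of $\n_1$ is then a sourceless current vanishing on $E$. The conditional probability of $x\ncon B$ is thus at most $p(E)$. As $A$ contains a path from $x$ to $y$, this proves \eqref{pa}. Inequality \eqref{pb} follows from \eqref{cond} and $X\le\av{\s_x\s_y}$.

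For \eqref{pc}, condition on the cluster of $x'$ and use $X^2\le X$ to insert the sources $x,y$ in $\n_1$. Then condition on the cluster of $x$ and insert $x',y'$ in the same way. This bounds the left side by the $\bP^{xyx'y'}$-probability of the same event. Explore the backbone from $x$, and then the one from $x'$. On the event they are disjoint and end at $y$ and $y'$. They define sets $(A,E)$ and $(B,F)$, and \eqref{CS} gives $p(E\cup F)\le\bP[A\ncon B]^{1/4}$.
\end{proof}

\begin{lemma}\label{hell}
Let $g\notin A$, and let $\mu_A$ be the law of the spins of $A$. For every odd function $F$ of these spins,
$$\bP[A\ncon g]^{1/2}\le\sum_{\eta\in\{\pm1\}^A}\sqrt{\mu_A(\eta)\mu_A(-\eta)}\le2\,\mu[F\le0]^{1/2}.$$
\end{lemma}

\begin{proof}
Let $Z_G(\eta)$ be the sum of the weights of the currents with sources in $A\cup\{g\}$, each multiplied by the product of $\eta$ over its sources in $A$. It is proportional to $\mu_A(\eta)$, and its average over $\eta$ is the weight $Z_G$ of the sourceless currents.

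Expand $Z_G(\eta)Z_G(-\eta)$ over pairs of currents. If $A\con g$, exchanging $\n_1$ and $\n_2$ along a path from $A$ to $g$ reverses the sign, so these terms cancel. Decomposing the other terms according to the cluster $\mathcal C$ of $g$, we get
$$Z_G(\eta)Z_G(-\eta)=\sum_{\mathcal C\cap A=\emptyset}w_{\mathcal C}Z_{G\setminus\mathcal C}(\eta)^2.$$
On the other hand, $Z_G^2\,\bP[A\ncon g]=\sum w_{\mathcal C}Z_{G\setminus\mathcal C}^2$. The first inequality is now the triangle inequality in $\ell^2(w)$. For the second, split the sum according to the sign of $F$ and use Cauchy--Schwarz.
\end{proof}

Freezing $\s_y$ to $+$ increases $\av{\s_x}$ by $\av{\s_x;\s_y}/(1+\av{\s_y})$. Together with GHS, this gives, for $\Lambda'\subset\Lambda$ and $h\ge0$,
\begin{equation}\label{freeze}
0\le\av{\s_x}^+_{\Lambda'}-\av{\s_x}^+_\Lambda\le\sum_{y\notin\Lambda',\ y\sim\Lambda'}\av{\s_x;\s_y}^+_\Lambda .
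\end{equation}

\begin{lemma}\label{gap}
Fix $K$, and let $\beta'\in[\beta_c/2,2\beta_c]$. Let either $\mathbb G=\Z^3$ and $h>0$, or $\mathbb G=\mathbb S_{4n}$ and $h\ge n^{-K}$. Assume that $a=\av{\s_0}_{\mathbb G,\beta',h/2}\ge n^{-1/2+\alpha}/100$. At parameters $(\beta',h)$, the following are negligible in $n$:
\begin{enumerate}
\item[\rm(a)] $\bP[\gamma\ncon g]$, for a path $\gamma$ of diameter at least $n$ in any finite subset of $\mathbb G$ with plus boundary condition;
\item[\rm(b)] $\av{\s_x}^+_{\Lambda_n}-\av{\s_x}_{\mathbb G}$, for $|x|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The path contains $n$ vertices which lie in a translate of $\Lambda_n$ and in distinct parallel coordinate planes. Let $\nu$ be the uniform probability on them. In a square of side $k$, a unit mass can be spread uniformly by a flow of energy $C\log k$. Spreading first within each plane and then across the planes, we send $\nu$ to the uniform measure on the cube with energy $C(\log n)/n$.

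We spread further, to a probability $\nu'$ with $\nu'\le h/4n$ pointwise. In $\Z^3$ this costs $C/n$. In the slab, we spread horizontally over a distance polynomial in $n$, at cost $C_K(\log n)/n$. Let $0\le\lambda\le n$. The field $h-2\lambda\nu'$ is at least $h/2$, so $\av{e^{-2\lambda\nu'\cdot\s}}_{\mathbb G}\le e^{-2\lambda a}$. By Cauchy--Schwarz and \eqref{GD},
$$\av{e^{-\lambda\nu\cdot\s}}_{\mathbb G}\le\exp\big(C_K\lambda^2(\log n)/n-\lambda a\big).$$
Thus $\mu_{\mathbb G}[\nu\cdot\s\le0]\le e^{-c_Ka^2n/\log n}$. By FKG, the same holds under plus boundary conditions, and Lemma~\ref{hell} gives (a). Part (b) follows from (a), Lemma~\ref{path} and \eqref{freeze}.
\end{proof}

As a first consequence,
\begin{equation}\label{arm}
\av{\s_0}^+_{\Lambda_r,\beta}\le Cr^{-1/3}\qquad\text{for }1\le r\le1/m.
\end{equation}
Indeed, for large $r$ choose $h$ with $\av{\s_0}_{\Z^3,\beta,h/2}=r^{-1/3}$. Then $\av{\s_0}_{\Z^3,\beta,h}\le2r^{-1/3}$ by GHS, and (b) applies. Polynomial one-arm decay at $\beta_c$ was proved earlier in \cite{One}.

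\subsection{An upper bound on the surface tension}

\begin{proposition}\label{small}
We have $\tau(e_1)\le Cm^{2+1/1000}$.
\end{proposition}

\begin{proof}
Set $n=\lfloor m^{-1/25}\rfloor$ and $S_c(s)=\av{\s_0\s_{se_1}}_{\beta_c}$. We distinguish two cases, according to the size of the critical bubble diagram up to scale $n$.

\medskip\noindent\textbf{First case: $s^3S_c(s)^2\le n^{1/8}$ for all $s\le n$.} We make a layer of the lattice sub-critical at small cost. Below $\beta_c$, the assumption and \eqref{IR} give $B\le n^{1/7}+C\chi/n$. They also give $B\le C\min_k(k+\chi/k)\le C\sqrt\chi$. Define $\beta'<\beta_c$ by $\chi(\beta')=n$. Integrating \eqref{AG}, with the first bound for $\chi\le n^2$ and the second beyond, we find
$$\beta-\beta'\le Cm^2+C\int_n^\infty B\,\frac{d\chi}{\chi^2}\le Cn^{-6/7}.$$
At $\beta'$, \eqref{IR} gives $\sum_i(i+2)S(i)\le C\sqrt n$. Then \eqref{DP} implies $k^3\le Cn(n+k\sqrt n)$ for $k=\mathcal L(\beta')$, so $\mathcal L(\beta')\le Cn^{3/4}$. Hence $\av{\s_0}^+_{\Lambda_r,\beta'}\le m^2$ for $r=\lceil n^{4/5}\rceil$.

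In a large box, lower the couplings from $\beta$ to $\beta'$ in the layer $|x_1|\le r+2$. Then lower to $0$ those between the planes $x_1=-1$ and $x_1=0$. At the end $Z^{e_1}=Z^+$. By \eqref{L2}, the derivative of $\log(Z^+/Z^{e_1})$ in the coupling of an edge $xy$ is at most $2\av{\s_x}^+\av{\s_y}^+$ throughout. Letting the box grow, we get
$$\tau(e_1)\le Cr(\beta-\beta')m^2+Cm^4\le Cn^{-1/40}m^2.$$

\medskip\noindent\textbf{Second case: $s^3S_c(s)^2>n^{1/8}$ for some $s\le n$.} We show that the cluster of a long path cannot avoid a sparse grid. By \eqref{IR}, $s\ge cn^{1/8}$. Put
$$\mathbb A=(\lfloor s/2\rfloor\Z)^3,\qquad J=\lceil s^2n^{-1/16}\rceil,\qquad N=11sJ,\qquad\rho=n^5,\qquad k=n^{24}.$$
Let $G$ be obtained from a box with plus boundary condition by deleting vertices. Assume that $G$ contains $\Lambda_\rho(z)$, and let $A\supset\mathbb A\cap\Lambda_N(z)$. We claim that
\begin{equation}\label{grid}
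\bP_G[z\con g\ncon A]\le n^{-1/40}\av{\s_z}_G^2 .
\end{equation}

For $u,v\in\Lambda_N(z)$, the correlation $\av{\s_u\s_v}_G$ lies between its free and plus values in $\Lambda_\rho(z)$. These differ by at most $C\rho^{-2/3}$, by \eqref{L2} and \eqref{arm}. They change by at most $C\rho^3m^2$ when $\beta$ is replaced by $\beta_c$. Therefore
$$|\av{\s_u\s_v}_G-\av{\s_u\s_v}_{\beta_c}|\le Cn^{-10/3}.$$
Since $N\le Cn^3$, we get $\av{\s_u\s_v}_G\le C/(1+|u-v|)$. We also get $\av{\s_u\s_v}_G\ge S_c(s)/2$ when $\|u-v\|_1\le s$.

Let $\gamma$ be a path from $z$ to $g$. For $1\le i\le J$, choose $y_i\in\gamma$ at distance $10si$ from $z$, and $a_i\in\mathbb A$ with $\|a_i-y_i\|_1\le3s/4$. Let $V_i$ contain one vertex of $\gamma$ at each $\ell^1$-distance $1,\dots,\lfloor s/4\rfloor$ from $y_i$. The variable
$$Y=\sum_{i\le J}\sum_{v\in V_i}\mathbf 1[v\con a_i]\big/\av{\s_v\s_{a_i}}_G^2$$
has mean $J\lfloor s/4\rfloor$ and vanishes on $\{\gamma\ncon A\}$. To bound its variance, use \eqref{three} for two terms with the same $i$. For $i\ne i'$, use $\bP[v\con a_i,\,v'\con a_{i'}]\le\av{\s_v\s_{a_i}\s_{v'}\s_{a_{i'}}}^2$ and \eqref{L1}. This gives
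$$\mathrm{Var}\,Y\le\frac{CJs\log s}{S_c(s)^2}+CJs^2\sum_{d\ge1}\Big(\frac1{(sd\,S_c(s))^2}+\frac1{(sd\,S_c(s))^4}\Big).$$
By Chebyshev's inequality, $\bP_G[\gamma\ncon A]\le C(s^2/J)n^{-1/8}\log n\le n^{-1/20}$. Now \eqref{pb} proves \eqref{grid}.

Work in $\Lambda_M$ with plus boundary condition, where $M\to\infty$, and let $\Pi=\Lambda_M\cap\{x_1=0\}$. By the Markov property and the symmetry in $\Pi$, the sum in Lemma~\ref{hell} for the set $\Pi$ equals $e^{O(M)}Z^{e_1}/Z^+$. It is therefore enough to prove that
\begin{equation}\label{plane}
-\log\bP[\Pi\ncon g]\le(Cn^{-1/40}m^2+o(1))|\Pi|.
\end{equation}
Divide $\Pi$ into squares of side $k$, and disconnect them from $g$ one after the other. Consider a square $Q$. Condition on the event $\mathcal H$ that the previous squares are not connected to $g$, and let $\mathcal C$ be the union of their clusters.

Disconnecting one more vertex always has conditional probability at least $1-\tanh^2(6\beta)$. Thus the squares within bounded distance of the boundary contribute $O(M)$ to \eqref{plane}, and we may assume that $\av{\s_x}^+\le2m$ within distance $3k$ of $Q$. Let $\Sigma$ be the boundary of the translate of $\Lambda_k$ centred on $Q$. Let $A$ be the set of points of $\mathbb A$ within distance $N$ of $\Sigma$, so that $|A|\le Ck^2n^{-1/16}$. If $Q\con g$, then either $A\con g$, or $z\con g\ncon A$ for some $z\in\Sigma$. By \eqref{grid} in the complement of $\mathcal C$,
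\begin{equation}\label{square}
\bP[Q\con g\mid\mathcal C]\le4m^2\Big(|A|+n^{-1/40}|\Sigma|+\#\{z\in\Sigma:\Lambda_\rho(z)\cap\mathcal C\ne\emptyset\}\Big).
\end{equation}

It remains to average the last term. The event $\mathcal H$ is determined by the cluster of $g$, outside of which we have sourceless currents on some subgraph $G$ of $\Z^3$. The probability that the cluster of $u$ stays in $\Lambda_r(u)$ has the form $\sum_Kw_K(Z_{G\setminus K}/Z_G)^2$, with $u\in K\subset\Lambda_r(u)$. By Griffiths' inequality, each term decreases when the vertices outside $\Lambda_r(u)$ are merged into one. The cluster therefore leaves $\Lambda_r(u)$ with probability at most $(\av{\s_0}^+_{\Lambda_r})^2$. By \eqref{arm}, $\bP[u\in\mathcal C\mid\mathcal H]\le C(1+|u_1|)^{-2/3}$ for $|u_1|\le2k$.

The last term of \eqref{square} thus has conditional mean at most $C\rho^3k^{4/3}\le Ck^2/n$. Hence $\bP[Q\con g\mid\mathcal H]\le Cn^{-1/40}m^2k^2\le1/2$. Taking the product over the squares gives \eqref{plane}.
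\end{proof}

\subsection{Proof of Proposition~\ref{conditions}}

Call $L$ \emph{thick} if it is a power of two and $m\ge L^{-1/2+\alpha}$. Let $L$ and $\ell$ be the smallest powers of two above $\tau(e_1)^{-1+\alpha}$ and $\tau(e_1)^{-1+2\alpha}$. Since $(1-2\alpha)^2/2>1/(2+1/1000)$, Proposition~\ref{small} shows that both are thick. Also $\ell/L\to0$ and $1/L\le L\tau(e_1)\to0$. We prove four lemmata before checking P1--P3. The first three hold for every thick $L$, and show that a thick slab is ordered.

\begin{lemma}\label{field}
Fix $K$. If $|\beta'-\beta|\le L^{-4}$ and $h\ge L^{-K}$, then $\av{\s_0}_{\mathbb S_L,\beta',h}\ge3m/4$, and the conclusions of Lemma~\ref{gap} hold in $\mathbb S_L$.
\end{lemma}

\begin{proof}
Write $a(h)$ for this magnetization. We have $\av{\s_0}^+_{\Lambda_{L/4},\beta'}\ge m-C/L$. Suppose that $a(2h)\ge3m/4$. By GHS, $a(h/2)\ge3m/16$. Lemma~\ref{gap} then applies at field $h$, and its part (b) gives $a(h)\ge3m/4$. The bound is clear for $h\ge1$, and we conclude by halving the field repeatedly.
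\end{proof}

We now remove the field. For $x\in\mathbb S_L$, let $M_x$ be the average of the spins in the vertical column of $x$.

\begin{lemma}\label{column}
Let $Q=\{1,\dots,L^{13}\}^2\times\Z_L$. For every boundary condition $\xi$, there is $x\in Q$ such that $\mu^\xi_Q[|M_x|\ge m/4]\ge1/L$.
\end{lemma}

\begin{proof}
We make the argument of \cite{Leb77} quantitative. Put $h=L^{-30}$, $\delta=L^{-8}$ and $\epsilon=\av{\s_0\s_{e_1}}^+_{\Lambda_{L/4},\beta}$. By Lemma~\ref{field}, Lemma~\ref{gap}(b) and monotone coupling, nearest-neighbour correlations in $\mathbb S_L$ at $(\beta-\delta,h)$ are at least $\epsilon-CL^3\delta$.

The function $|Q|^{-1}\log Z^\xi_Q$ is within $CL^{-13}$ of the free energy of $\mathbb S_L$ in the field $h$. Both are convex in $\beta$. The average of $\av{\s_y\s_z}^\xi_Q$ over the edges is therefore at least
$$\epsilon-CL^3\delta-CL^{-13}/\delta=\epsilon-CL^{-5}.$$
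On the other hand, $\av{\s_y\s_z}^+_Q\le\epsilon$ at distance more than $L$ from the boundary. The differences $\av{\s_y\s_z}^+_Q-\av{\s_y\s_z}^\xi_Q$ are nonnegative, so their sum along some column is at most $CL^{-4}$.

Next, $\av{\s_y}^+_Q\ge3m/4-h|Q|\ge m/2$, so $\av{\s_x\s_y}^+_Q\ge m^2/4\ge1/L$. Fix $x$ in the column just found and move $y$ along it. By \eqref{L3}, the ratio $\av{\s_x\s_y}^\xi_Q/\av{\s_x\s_y}^+_Q$ stays within $CL^{-2}$ of $1$. Thus $\av{M_x^2}^\xi_Q\ge m^2/8$, and $\mu^\xi_Q[|M_x|\ge m/4]\ge m^2/16\ge1/L$.
\end{proof}

\begin{lemma}\label{long}
Let $r,w$ be powers of two with $L^{60}\le r\le w\le r^9$. Let $\gamma,\gamma'$ be paths of horizontal diameter at least $r/16$ in the torus $\Z_r\times\Z_w\times\Z_L$. Then:
\begin{enumerate}
\item[\rm(a)] $\bP[\gamma\ncon\gamma']\le e^{-r^{1/4}}$;
\item[\rm(b)] if a set containing $\gamma'$ is frozen to $+$, then $\bP[\gamma\ncon g]\le e^{-r^{1/4}}$.
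\end{enumerate}
\end{lemma}

\begin{proof}
We use a Peierls argument. Divide the torus into blocks of horizontal side $R=L^{14}$. A block is \emph{good} if it contains a column with $|M_x|\ge m/4$, and if $M$ varies by at most $m/8$ over the block and its eight neighbours.

By Lemma~\ref{column}, applied in $cL^2$ disjoint boxes, the first condition fails with probability at most $e^{-cL}$, whatever the spins outside the block. For the second, the uniform measures on two nearby columns are joined by a local flow of energy $C(\log L)/L$, and the energies of flows with disjoint supports add up. Recall that $m^2L\ge L^{2\alpha}$. By \eqref{GD} and a union bound over pairs of columns, any $i$ given blocks are all bad with probability at most $\delta^i$, where $\delta$ is negligible in $L$.

Give each block the sign of its magnetization, and draw the contours between blocks of opposite signs. Blocks along a contour are bad. Let $k=\lceil r^{1/3}\rceil$. With probability at least $1-e^{-k}$, all contours have length less than $k$. The blocks surrounded by no contour then have a common sign $\varsigma$.

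Choose $x_1,\dots,x_k\in\gamma$ at mutual horizontal distances at least $10kR$. We have $\varsigma M_{x_i}\ge m/8$, unless the block of $x_i$ is bad or surrounded by a contour. For distinct $i$, these exceptions involve disjoint sets of bad blocks. A given set of $j$ indices is therefore exceptional with probability at most $(C\sqrt\delta)^j$. Hence, outside an event of probability $2e^{-k/L^2}$, at most $k/L^2$ indices are exceptional.

For any coefficients $|a_i|\le1$, flows along the columns and \eqref{GD} give
\begin{equation}\label{conc}
\mu\Big[\Big|\sum_ia_i(\s_{x_i}-M_{x_i})\Big|\ge\frac{km^2}{400}\Big]\le2e^{-ck/L^3}.
\end{equation}
Let $F(\s)=\sum_i\s_{x_i}$, and let $\s'$ be an independent copy of $\s$. Write
$$F(\s\s')=\sum_iM_{x_i}M'_{x_i}+\sum_i\s'_{x_i}(\s_{x_i}-M_{x_i})+\sum_iM_{x_i}(\s'_{x_i}-M'_{x_i}).$$
When both copies have at most $k/L^2$ exceptional indices, the first sum times $\varsigma\varsigma'$ is at least $km^2/100$. Each of the other two sums is controlled by \eqref{conc} after conditioning on one copy. Thus, with probability at least $1-Ce^{-ck/L^3}$, we have $\varsigma\varsigma'F(\s\s')>0$, and likewise $\varsigma F(\s)>0$. The same holds for the function $F'$ built from $\gamma'$. Note that $k/L^3\gg r^{1/4}$.

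For (a), realize $\s\s'$ by giving independent signs to the clusters. On $\{\gamma\ncon\gamma'\}$, the product $F(\s\s')F'(\s\s')$ has a symmetric law. So $\bP[\gamma\ncon\gamma']$ is at most twice the probability that this product is nonpositive.

For (b), the frozen measure dominates $\mu[\,\cdot\mid F'(\s)>0]$. It therefore gives probability at most $Ce^{-ck/L^3}$ to $\{F\le0\}$, and Lemma~\ref{hell} applies.
\end{proof}

The last lemma turns these connection estimates into bounds on traces. Consider a ferromagnetic model on a product graph $G_0\times\Z_r$, with $r$ even and possibly a ghost, which is invariant under the rotations of $\Z_r$. Let $T$ be its symmetric transfer matrix, which is positive definite. Call a cluster \emph{winding} if it avoids $g$ and contains two vertices whose coordinates in $\Z_r$ differ by $r/2$.

\begin{lemma}\label{trace}
We have $\|T\|^r/\Tr T^r\ge\bP[\text{no winding cluster}]$. If there is no ghost, then also $\|T\|^r/\Tr T^r\ge\frac12-\bP[\text{at least two winding clusters}]$.
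\end{lemma}

\begin{proof}
The left side is at least $\Tr T^{2r}/(\Tr T^r)^2$. Call \emph{seam} the set of edges between the layers $r-1$ and $0$. A current on the double cover $G_0\times\Z_{2r}$ is a pair $(\n_1,\n_2)$ on $G_0\times\Z_r$, the two sheets being exchanged along the seam. It is sourceless exactly when $\n=\n_1+\n_2$ is sourceless and the sources of $\n_1$, other than $g$, are the vertices of layer $0$ whose seam edge is odd in $\n$.

Given $\n$, such an $\n_1$ exists if and only if each cluster avoiding $g$ carries an even total current on the seam. In that case, by switching, these $\n_1$ have the same total weight as the sourceless ones. So $\Tr T^{2r}/(\Tr T^r)^2$ is the $\bP$-probability of this parity condition.

A cluster violating the condition contains a cycle crossing the seam an odd number of times, and is therefore winding. Finally, the total current on the seam is even with probability at least $1/2$, because $\n_1$ and $\n_2$ are i.i.d. If it is even and there is no ghost, the number of violating clusters is even.
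\end{proof}

We use the lemma through the following observation. Let $T_\pm$ be positive definite, with $\Tr T_-^s\le\Tr T_+^s\le2\|T_+\|^s$, and put $\varrho=\|T_-\|/\|T_+\|$. Since $\|T\|^r\le\Tr T^r\le\|T\|^{r-s}\Tr T^s$,
\begin{equation}\label{ratio}
\tfrac12\varrho^{\,r}\le\Tr T_-^r/\Tr T_+^r\le2\varrho^{\,r-s}\qquad\text{for }r\ge s.
\end{equation}

We also recall the subadditive construction of the surface tension \cite{MMR}. Put $\tau_\Omega(x)=-\lim_{H\to\infty}\frac1H\log D_{H,\Omega}(x)$. Let $\Omega_k$ be the square centred at $kx/2$ which the cut from $0$ to $kx$ splits in two. Then
\begin{equation}\label{sub}
\tau_\Omega(x)\ge\tau(x),\qquad\tau_{\Omega_k}(kx)/k\longrightarrow\tau(x).
\end{equation}
The inequality comes from FKG, on tiling a large interface by translates of the cut. The matching upper bound comes from stacking cubes. A quarter turn identifies $\tau(x^\perp)$ with $\tau(x)$.

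\begin{proof}[Proof of {\rm P1}]
Flipping the spins on one side of the cut shows that $D_{H,\Omega_k}(kx)=Z^\pm_H/Z^+_H$, where $\pm$ is a Dobrushin boundary condition for $\Omega_k\times\Z_H$. We claim that
\begin{equation}\label{cover}
Z^\pm_{2H}/Z^+_{2H}\le(Z^\pm_H/Z^+_H)^2.
\end{equation}
We use duplicate variables as in \cite{Leb74}. Take two independent plus configurations on $\Omega_k\times\Z_H$, and let $K$ be the set where they differ. Its law $\pi(K)$ is proportional to $Z^{\rm free}(K)Z^+(K^c)$, both partition functions being at inverse temperature $2\beta$. By Griffiths' inequality, $\pi$ satisfies the FKG lattice condition.

A configuration on $\Omega_k\times\Z_{2H}$ is also a pair of configurations. Exchanging the sheets along the seam reverses the seam couplings inside $K$ and changes nothing in $K^c$. Let $a(K)$ be the factor by which this changes $Z^{\rm free}(K)$, and let $b(K)=Z^\pm(K^c)/Z^+(K^c)$. By the random-cluster representation, $a$ is decreasing and $b$ is increasing. Therefore
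$$\frac{Z^\pm_{2H}}{(Z^+_H)^2}=\pi[ab]\le\pi[a]\,\pi[b]=\frac{Z^+_{2H}}{(Z^+_H)^2}\Big(\frac{Z^\pm_H}{Z^+_H}\Big)^2,$$
which is \eqref{cover}. Iterating from $H=L$ gives $D(kx)\ge D_{L,\Omega_k}(kx)\ge e^{-L\tau_{\Omega_k}(kx)}$. We conclude by \eqref{sub}.
\end{proof}

\begin{proof}[Proof of {\rm P2}]
Let $\mu_N$ be the plus measure on $[-N,N]^2\times\Z_L$, with $N\ge L^{60}$ a power of two. View $\mu_{2N}$ as a frozen measure on the torus of horizontal side $8N$. Lemma~\ref{long}(b), Lemma~\ref{path} and \eqref{freeze} show that, on $[-N/2,N/2]^2\times\Z_L$, the magnetizations of $\mu_N$ and $\mu_{2N}$ differ by at most $e^{-cN^{1/4}}$. Sum over dyadic scales and use a monotone coupling. On this set, $\mu_N$ is then within $e^{-N^{1/5}}$ of the plus state of $\mathbb S_L$ in total variation.

Take $N=L^{7000}$ and $\Omega=[-N,N]^2$. For $|x|\le n^2$ and a shortest cut, the observable defining $D(x)$ lies between $e^{-CLn^2}$ and $e^{CLn^2}$. As $N^{1/5}\gg Ln^2$, we get $D(x)\le2D_{L,\Omega}(x)$.

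Let $T_+$ be the vertical transfer matrix of $\Omega$ with plus boundary condition, and $T_-$ the one with the couplings of the cut reversed. Add the field $h=(\ell^2|\Omega|)^{-1}$ on $\Omega\times\Z_\ell$. The integer $\ell$ is thick and $|\Omega|$ is polynomial in $\ell$. By Lemma~\ref{field} and \eqref{pb}, the probability of a winding cluster is thus negligible. Removing the field changes $\Tr T_+^\ell$ and $\|T_+\|^\ell$ by factors at most $e^{1/\ell}$, so Lemma~\ref{trace} gives $\Tr T_+^\ell\le2\|T_+\|^\ell$. By \eqref{ratio} and \eqref{sub},
\[D_{L,\Omega}(x)=\Tr T_-^L/\Tr T_+^L\le2e^{-(L-\ell)\tau_\Omega(x)}\le2e^{-(L-\ell)\tau(x)}.\qedhere\]
\end{proof}

\begin{proof}[Proof of {\rm P3}]
We show that confining the interface to a strip of polynomial width costs little. Let $w\ge L^{480}$ be a power of two. Consider $\Z\times\{0,\dots,w\}\times\Z_L$, with its two sides frozen to $(+,+)$ or to $(+,-)$. Let $T_+$ and $T_-$ be the corresponding transfer matrices along $\Z$, and put $t_w=\log(\|T_+\|/\|T_-\|)\in[0,2\beta L]$.

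Let $D_w\le D$ be the disorder correlation in the $(+,+)$ strip, for a straight cut along its middle. Flipping the spins on one side of the cut and modifying $O(Lw)$ edges at its ends gives
\begin{equation}\label{strip}
|\log D_w(ke_1)+kt_w|\le CLw\qquad\text{for every }k\ge1.
\end{equation}
The function $D_w$ is supermultiplicative and tends to $D$ as $w\to\infty$. Hence $t_w\to t(e_1)$, and we need a rate for this convergence.

Let $s$ be the power of two with $s^8\le w<(2s)^8$, and let $r=s^2$. Let $\theta(w)=\Tr T_-^r/\Tr T_+^r$. For other widths $w'$, define $\theta(w')$ in the same way, with the same $r$. The $(+,+)$ strip with period $s$ is a torus with one frozen layer. Lemma~\ref{long}(b), \eqref{pb} and Lemma~\ref{trace} give $\Tr T_+^s\le2\|T_+\|^s$, for the widths $w$ and $2w$. By \eqref{ratio},
\begin{equation}\label{theta}
\theta(w)\le2e^{-(r-s)t_w},\qquad\theta(2w)\ge\tfrac12e^{-rt_{2w}}.
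\end{equation}

Now use the transfer matrix $T$ across the strip, acting on configurations of $\Z_r\times\Z_L$ and normalized by $\|T\|=1$. Then $\theta(w')=T^{w'}(+,-)/T^{w'}(+,+)$. Lemma~\ref{long}(a), \eqref{pc} and Lemma~\ref{trace} give $\Tr T^r\le5/2$. Apart from $1$ and the second eigenvalue $\lambda$, all eigenvalues are therefore at most $(3/4)^{1/r}$. The top unit eigenvector is even under spin flip and has entries at least $e^{-CrL}$. The second one can be chosen even or odd.

Consequently, for $w'\ge w/2$ and up to errors $e^{-cr^3}$, either $\theta(w')=1$, or
$$\theta(w')=\frac{1-b\lambda^{w'}}{1+b\lambda^{w'}}\qquad\text{for some }b\ge0\text{ independent of }w'.$$
The errors are much smaller than $\theta(w')\ge e^{-2\beta rL}$. In the second case, $f(w')=1-b\lambda^{w'}$ is concave and positive at $w/2$, so $f(2w)\le3f(w)$. In both cases $\theta(2w)\le7\theta(w)$.

With \eqref{theta}, this gives $t_w-t_{2w}\le CL/s\le CLw^{-1/8}$. Summing over dyadic widths, $t_w\le t(e_1)+CLw^{-1/8}$. Property P3 now follows from \eqref{strip} with $w=L^{480}$ and $k=n$.
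\end{proof}

\end{document}
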